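\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bd}{\partial}
\newcommand{\st}{\operatorname{st}}
\newcommand{\colim}{\operatorname*{colim}}

\begin{document}

\title{Small resolutions and the fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when two closed oriented PL manifolds of dimension at least six, with arbitrary fundamental group, are small resolutions of the same pseudomanifold. The complete invariant is the chain complex of the universal cover with a duality structure lying between the symmetric structure of Mishchenko and the visible structure of Weiss. The symmetric structure suffices if the group has no element of order two, but it does not suffice in general.
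\end{abstract}

\tableofcontents

\section{Introduction}

Goresky and MacPherson showed that the intersection homology of a space is the ordinary homology of any small resolution of it \cite[Section 6.2]{GM2}. This gives a test for every other invariant of manifolds. If the invariant is to extend to singular spaces in the same way, it must agree on any two small resolutions of one space. Goresky and MacPherson observed that the cup product fails this test, and they asked which Chern numbers pass it \cite[Problem 10]{GMP}. Part of the cup product does survive. The diagonal map of Friedman and McClure \cite{FM1} pairs two classes of middle perversity to give a number, and in \cite{FM2} its equivariant chain-level form gives the symmetric signature of a Witt space.

In this paper we find everything that passes the test, for manifolds with any fundamental group $G$. The resolutions we allow are semialgebraic and need not be complex algebraic (Definition \ref{D: small}). Let $C(M)$ be the chain complex of the universal cover of $M$. In Section \ref{S: Q} we define a functor $Q$ with natural maps
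\[
Q^v(C)\to Q(C)\to Q^s(C).
\]
Here $Q^s$ classifies the symmetric structures of Mishchenko and Ranicki \cite{Mi,Ra}, and $Q^v$ classifies the visible structures of Weiss \cite{We}. The diagonal of a closed oriented $n$-manifold gives a class $\varphi_M\in\pi_nQ(C(M))$.

\begin{theorem}\label{T: main}
Let $M$ and $M'$ be closed connected oriented PL manifolds of dimension $n\geq 6$. They are small resolutions of the same oriented pseudomanifold if and only if there are an isomorphism $\pi_1M\cong\pi_1M'$ and an equivariant chain homotopy equivalence $C(M)\to C(M')$ which is the identity on $H_0$ and takes $\varphi_M$ to $\varphi_{M'}$.
\end{theorem}

We prove more than this (Theorem \ref{T: closed}). Any prescribed equivalence can be realized, and any finite number can be realized over a single pseudomanifold. If the Whitehead group of $G$ vanishes, one pseudomanifold serves for the whole equivalence class of $M$.

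In particular, homotopy equivalent manifolds of dimension at least six are always small resolutions of a common space. It follows that the Novikov conjecture for $G$ is equivalent to the statement that higher signatures pass the test (Corollary \ref{C: Novikov}).

When $G$ has no element of order two, $Q=Q^s$. The duality pairing with its higher symmetries is then the complete invariant. Elements of order two give a secondary obstruction.

\begin{theorem}\label{T: example}
There are two closed oriented $6$-manifolds with fundamental group $\Z\times\Z/2$ which have equivalent symmetric Poincar\'e complexes and are not small resolutions of a common pseudomanifold.
\end{theorem}

To explain our method, suppose first that $M$ is a union $P\cup_EP^*$ of regular neighborhoods of two polyhedra of dimension at most $n/2-1$. Collapsing the two polyhedra gives a small resolution of the suspension of $E$, and we may follow it by the suspension of any small resolution $E\to Z$. So if $M'$ splits in the same way along $E'$, it is enough to solve the problem for $E$ and $E'$. A closed manifold with homology in the middle dimension has no such splitting. But once a neighborhood of its $2$-skeleton is removed it does have one, because the middle homology can be absorbed in the way the hypersurface meets the boundary. We choose this splitting algebraically, so that it can be made in $M$ and $M'$ at once. Repeating the process leads to hypersurfaces of dimension five, and these turn out to be homeomorphic. The functor $Q$ is needed to match the $2$-skeleta at the start and to apply the Whitney trick at the end.

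\begin{remark}
The closest earlier work concerns characteristic numbers. Totaro \cite{To} showed that the Chern numbers unchanged by classical flops are those of the complex elliptic genus, and McTague \cite{McT} treated Stiefel--Whitney numbers. Grinberg \cite{Gr} used surgery to study topological resolutions of isolated singularities. Splitting a manifold into two thickenings is familiar from the theory of doubles and open books \cite{Wi}. The idea of making a new duality structure by truncating the linear part of a quadratic functor comes from \cite{CDH}. The part of Wall's self-intersection invariant carried by elements of order two, which is what $Q$ detects in dimension six, was exploited by Freedman and Quinn \cite[Chapter 10]{FQ}.
\end{remark}

\begin{remark}
We do not treat nonorientable manifolds, dimensions below six, or pseudomanifolds which have no small resolution.
\end{remark}

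The paper is organized as follows. Section \ref{S: background} fixes notation and lists the results we quote. Section \ref{S: Q} defines $Q$ and establishes its properties. In Section \ref{S: invariance} we prove the ``only if'' part of Theorem \ref{T: main}. In Section \ref{S: boundary} we construct small resolutions for manifolds with boundary, and in Section \ref{S: closed} we deduce the closed case. Section \ref{S: cor} contains the corollaries and the proof of Theorem \ref{T: example}.

\section{Background}\label{S: background}

Manifolds are compact, connected, oriented and PL unless we say otherwise.

\subsection{Small resolutions}

\begin{definition}\label{D: small}
Let $M$ be an $n$-manifold and $X$ a compact polyhedron. A \emph{small resolution} is a continuous semialgebraic surjection $f:M\to X$ with connected fibers such that
\[
\dim\{x\in X\mid \dim f^{-1}(x)\geq r\}\leq n-2r-2\qquad\text{for all } r\geq 1.
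\]
A set of negative dimension is understood to be empty. If $M$ has a boundary, we require the fibers over a neighborhood of $f(\bd M)$ to be points, and we identify $\bd M$ with its image $\bd X$.
\end{definition}

Such an $f$ is a homeomorphism over the complement of a closed set of codimension at least four, and $X$ is an oriented pseudomanifold (with boundary, if $M$ has one). For a resolution of a normal complex projective variety, the inequality is equivalent to smallness in the sense of \cite{GM2}.

\subsection{Chain complexes}

Fix a group $G$, and let $\Lambda=\Z[G]$ with the involution $\bar g=g^{-1}$. Our spaces $Y$ come with $G$-coverings $\tilde Y$, and subspaces carry the restricted coverings. We write $C(Y)$ for the chains of $\tilde Y$. We say that $Y$ \emph{has group $G$} if $\tilde Y$ is connected and simply connected.

We work in the stable $\infty$-category of bounded complexes of finitely generated free $\Lambda$-modules. Thus quotients, pushouts and pullbacks are homotopy ones, and commutative diagrams include their homotopies. A complex \emph{has degrees in $[a,b]$} if it is equivalent to a finitely generated free complex concentrated in those degrees. If $C$ has degrees $\leq b$, its homology vanishes below $a$, and $a<b$, then $C$ has degrees in $[a,b]$. When $a=b$ it is a stably free module in degree $a$.

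We write $C\otimes D$ for $(C\otimes_\Z D)_{hG}$ and $C^\vee$ for the $\Lambda$-dual of $C$. A \emph{point of degree $n$} in a spectrum $T$ is a point of $\Omega^{\infty+n}T$. A point of degree $n$ in $C\otimes D$ is the same as a map $C^\vee[n]\to D$. We will use the following observation several times.

\begin{lemma}\label{L: unique}
Let $B\to C$ be a map such that $C/B$ has no homology below degree $k$, and suppose $D$ has no homology above degree $r$. The space of extensions of a map $B\to D$ over $C$ is empty or contractible if $k\geq r+1$, and it is contractible if $k\geq r+2$.
\end{lemma}

\begin{proof}
The mapping spectrum from $C/B$ to $D$ has no homotopy above degree $r-k$.
\end{proof}

\subsection{Results from geometric topology}

Besides general position, the Whitney trick and the $s$-cobordism theorem \cite{RS,Wa2}, we need the following.

\begin{enumerate}
\item[(G1)] If $(Y,Y_0)$ is an $m$-connected pair of simply connected spaces, $m\geq1$, the Hurewicz map is onto in degrees $m+1$ and $m+2$.

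\item[(G2)] Let $R$ be a PL $d$-manifold, possibly noncompact. If $i\leq d-3$ and $(R,\bd R)$ is $(2i-d+1)$-connected, every map $(D^i,S^{i-1})\to(R,\bd R)$ is homotopic through maps of pairs to a proper embedding \cite[Chapter VIII]{Hu1}, \cite{Hu3}.

\item[(G3)] Concordant embeddings of a closed (possibly disconnected) manifold in codimension at least three are ambient isotopic \cite{Hu2}.

\item[(G4)] Let $Y$ be a finite complex with group $G$ such that $C(Y)$ has degrees $\leq q$. If $q\geq3$, then $Y$ is homotopy equivalent to a finite $q$-complex \cite{Wa1}. If $q=2$, this holds after wedging $Y$ with finitely many $2$-spheres \cite{Co}.

\item[(G5)] Let $K$ and $Y$ have group $G$, with $K$ a $2$-complex. Every map $C(K)\to C(Y)$ which is the identity on $H_0$ is homotopic to one induced by a map $K\to Y$.
\end{enumerate}

For (G5), start with any map inducing the identity of $G$. It differs from the given chain map by a class in $H^2(K;\pi_2Y)$, which can be removed by changing the map on the $2$-cells.

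In (G4) the equivalence may be taken to be simple. For $q\geq3$, any torsion can be corrected by attaching $2$-cells and $3$-cells. For $q=2$, represent the torsion by a matrix in $GL_s(\Lambda)$, wedge on $s$ more $2$-spheres, and let the inverse matrix act on them.

\section{The refined symmetric structure}\label{S: Q}

\subsection{The functor $Q$}

The group $\Z/2$ acts on $C\otimes_\Z C$ by interchanging the factors. The quadratic, visible and symmetric functors are
\[
Q^q(C)=(C\otimes C)_{h\Z/2},\quad
Q^v(C)=\bigl((C\otimes_\Z C)^{h\Z/2}\bigr)_{hG},\quad
Q^s(C)=(C\otimes C)^{h\Z/2}.
\]
There are natural maps $Q^q\to Q^v\to Q^s$. Their cofibers are exact functors to spectra, since the Tate construction on a tensor square is exact.

To evaluate these cofibers at $\Lambda$, decompose $G\times G$ into orbits of $G\times\Z/2$. There is the diagonal, there is an orbit $\{(x,xg)\}$ for each $g$ of order two, and the other orbits are free. A free orbit contributes $\Z$ to all three functors. The diagonal contributes $\Z_{h\Z/2}$ to $Q^q$ and $\Z^{h\Z/2}$ to the other two. The orbit of $g$ contributes $\Z^{h\Z/2}$ to $Q^s$ and $\Z_{h\Z/2}$ to the other two. In each case the map from $\Z_{h\Z/2}$ to $\Z^{h\Z/2}$ is the norm, whose cofiber $\Z^{t\Z/2}$ has homotopy $\F_2$ in even degrees and $0$ in odd degrees. Hence there is a cofiber sequence
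\begin{equation}\label{E: visible}
Q^q(C)\to Q^v(C)\to (C_\Z\otimes_\Z C_\Z)^{t\Z/2},\qquad C_\Z=\Z\otimes_\Lambda C.
\end{equation}
Also, an exact functor to spectra is the tensor product with its value at $\Lambda$. So the cofiber of $Q^v(C)\to Q^s(C)$ is $L\otimes_\Lambda C$, where $L$ is a right $\Lambda$-module spectrum whose underlying spectrum is a sum of copies of $\Z^{t\Z/2}$, one for each element of order two.

\begin{definition}
$Q(C)$ is the fiber of the composite
\[
Q^s(C)\to L\otimes_\Lambda C\to(\tau_{\leq4}L)\otimes_\Lambda C,
\]
where $\tau_{\leq4}$ is Postnikov truncation.
\end{definition}

Given maps $D_1\to D\leftarrow D_2$ with pullback $D_0$, write $Q(D_1,D_2)$ for the pushout of $Q(D_1)\leftarrow Q(D_0)\to Q(D_2)$.

\begin{lemma}\label{L: Q}
\begin{enumerate}
\item If $G$ has no element of order two, then $Q=Q^s$.
\item If $C$ has degrees $\geq k$, then $\pi_jQ^v(C)\to\pi_jQ(C)$ is an isomorphism for $j\leq k+4$.
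\item If $C$ has degrees $\leq r$, then $\pi_jQ(C)=0$ for $j>\max(2r,r+3)$.
\item With $U=D/D_1$, there is a natural equivalence
\[
Q(D_1,D_2)\simeq Q(D)\times_{U\otimes D}(U\otimes D_2).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In part 1, $L=0$. For part 2, the cofiber of $Q^v(C)\to Q(C)$ is $(\tau_{\geq6}L)\otimes_\Lambda C$, which has no homotopy below degree $k+6$. For part 3, $Q^s(C)$ has no homotopy above degree $2r$ and $(\tau_{\leq4}L)\otimes_\Lambda C$ has none above degree $r+4$.

For part 4, apply $C\mapsto C\otimes C$ to the square formed by $D_0,D_1,D_2,D$. The total cofiber is the sum of two copies of $U\otimes D/D_2$, interchanged by $\Z/2$. So the total cofiber for $Q^s$ is $U\otimes D/D_2$. The same is true for $Q$, which differs from $Q^s$ by an exact functor. Thus $Q(D_1,D_2)$ is the fiber of $Q(D)\to U\otimes D\to U\otimes D/D_2$.
\end{proof}

\subsection{Equivalences and decompositions}

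The diagonal of $\tilde Y$ and the Eilenberg--Zilber theorem give a $G$-map $C(Y)\to(C(Y)\otimes_\Z C(Y))^{h\Z/2}$. Taking coinvariants, we obtain a natural map
\[
\Delta:C_*(Y;\Z)\to Q^v(C(Y))\to Q(C(Y)).
\]
For a closed $n$-manifold $M$, let $\varphi_M$ be the image of the fundamental cycle. It is a point of degree $n$, and its image in $C(M)\otimes C(M)$ is the cap product equivalence $C(M)^\vee[n]\to C(M)$. For an $n$-manifold $W$ with boundary, the fundamental chain gives a null-homotopy $\varphi_W$ of the image of $\varphi_{\bd W}$ in $Q(C(W))$.

\begin{definition}\label{D: equivalence}
Let $W$ and $W'$ be $n$-manifolds with group $G$ and the same (possibly empty) boundary. A \emph{$Q$-equivalence} is an equivalence $h:C(W)\to C(W')$ under $C(\bd W)$ which is the identity on $H_0$ and takes $\varphi_W$ to $\varphi_{W'}$, up to homotopy of null-homotopies.
\end{definition}

If the boundary is not empty, the last condition says that the map
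\begin{equation}\label{E: rho}
\rho=(h,1):C(V)\to C(W'),\qquad V=W\cup_{\bd W}-W',
\end{equation}
takes $\varphi_V$ to zero in $\pi_nQ(C(W'))$.

A \emph{decomposition} $W=P\cup_EP^*$ is a splitting along a properly embedded, locally flat hypersurface $E$. It induces a decomposition $\bd W=A\cup_HA^*$, with $H=\bd E$. The next proposition is a form of Ranicki's correspondence between symmetric complexes and Poincar\'e pairs \cite{Ra}; see also \cite{CDH}.

\begin{proposition}\label{P: split}
Let $W=P\cup_EP^*$ and $W'=P'\cup_{E'}P'^*$ induce the same decomposition of the common boundary. Let $h$ be a $Q$-equivalence, and let $h_P:C(P)\to C(P')$ be an equivalence under $C(A)$ which is compatible with $h$. Then there are compatible equivalences $h_{P^*}:C(P^*)\to C(P'^*)$ under $C(A^*)$ and $h_E:C(E)\to C(E')$ under $C(H)$ such that $h=h_P\cup_{h_E}h_{P^*}$. They preserve the image of the fundamental chain in $Q(C(P),C(P^*))$. In particular $h_E$ takes $\varphi_E$ to $\varphi_{E'}$.
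\end{proposition}

\begin{proof}
By naturality of $\Delta$, the fundamental cycle of $\bd W$ gives a point $\beta$ of degree $n-1$ in $Q(C(A),C(A^*))$. The fundamental chain of $W$ gives a null-homotopy of $\beta$ in $Q(C(P),C(P^*))$ which lifts $\varphi_W$.

Use $h$ and $h_P$ to identify the triples $(C(W),C(P),\varphi_W)$ and $(C(W'),C(P'),\varphi_{W'})$. Call the result $(D,D_1,\varphi)$, and put $U=D/D_1$. Consider the pairs $(D_2,\psi)$ consisting of a factorization $C(A^*)\to D_2\to D$ and a null-homotopy $\psi$ of $\beta$ in $Q(D_1,D_2)$ lifting $\varphi$. Each of our two decompositions gives such a pair.

The point $\beta$ determines a map $U^\vee[n-1]\to C(A^*)$; let $R$ be its cofiber. The null-homotopy $\varphi$ determines a map $R\to D$ under $C(A^*)$. By Lemma \ref{L: Q}(4), a pair $(D_2,\psi)$ is the same as a factorization $R\to D_2\to D$. For the pair given by $W$, the map $R\to C(P^*)$ becomes, modulo $C(A^*)$, the cap product
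\[
C(P^*,E)^\vee[n]\to C(P^*,A^*).
\]
This is an equivalence by Lefschetz duality, so the factorization is equivalent to $R=R\to D$. The same holds for $W'$. Hence the two pairs are equivalent, which gives $h_{P^*}$. Taking pullbacks gives $h_E$. Finally, the connecting map $Q(C(P),C(P^*))\to Q(C(E))[1]$ takes $\beta$ to $\varphi_H$ and $\psi$ to $\varphi_E$.
\end{proof}

\subsection{Self-intersections}

Recall from \cite[Chapter 5]{Wa2} that immersed $3$-spheres in a $6$-manifold with group $G$ have intersections $\lambda(s,s')\in\Lambda$ and self-intersections $\mu(s)\in\Lambda/\{u+\bar u\}$, with $\lambda(s,s)=\mu(s)-\overline{\mu(s)}$. Write $\tilde\mu(s)$ for the class of $\mu(s)$ modulo multiples of $1$.

\begin{lemma}\label{L: mu}
The group $\pi_6Q(\Lambda[3])$ is the quotient of $\Lambda/\{u+\bar u\}$ by the multiples of $1$. If $s$ is an immersed $3$-sphere in a closed $6$-manifold $V$ with group $G$, and $x:C(V)\to\Lambda[3]$ is its Poincar\'e dual, then $x_*\varphi_V=\pm\tilde\mu(s)$.
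\end{lemma}

\begin{proof}
By Lemma \ref{L: Q}(2) we may use $Q^v$. In \eqref{E: visible} we have $\pi_6Q^q(\Lambda[3])=\Lambda/\{u+\bar u\}$, and the Tate term has $\pi_6=0$ and $\pi_7=\F_2$. The generator of $\pi_7$ maps to $1$, by comparison with the trivial group, for which $\pi_6Q^v(\Z[3])=0$. This proves the first statement.

Make $s$ generic, and let $N$ be a regular neighborhood of its image. Then $F=\pi_1N$ is free. The map $x$ factors through the dual $C(N,\bd N)\to\Lambda[3]$ of $s$ in $N$, which is induced from the corresponding map over $\Z[F]$. The visible construction and $\tilde\mu$ are natural for $F\to G$, so it is enough to prove the formula in $N$ with coefficients $\Z[F]$. Since $F$ has no element of order two, the symmetrization $u\mapsto u-\bar u$ is injective on the quotient in question. It takes both sides to $\pm\lambda(s,s)$.
\end{proof}

\section{Invariance under small resolutions}\label{S: invariance}

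Let $f:M\to X$ and $f':M'\to X$ be small resolutions of dimension $n$ which induce the same orientation. In this section $n$ is arbitrary.

By Hardt's theorem \cite{Ha}, $X$ has a semialgebraic triangulation such that $f$ and $f'$ are trivial over each open simplex. Let $S$ be a subcomplex of dimension $\leq n-4$, disjoint from $\bd X$, outside of which all fibers are points. If $\sigma\subset S$ has codimension $c$, the fibers over its interior $\sigma^\circ$ have dimension at most
\[
r_c=\lfloor c/2\rfloor-1.
\]
So $f^{-1}(\sigma^\circ)$ has codimension at least $c-r_c\geq r_c+2\geq3$. By general position, $\pi_1M\cong\pi_1(X-S)\cong\pi_1M'$. We call this group $G$ and identify the universal covers over $X-S$.

Let $\st\sigma$ be the open star of $\sigma$, and put $M_\sigma=f^{-1}(\st\sigma)$. For $x\in\sigma^\circ$ the inclusion $f^{-1}(x)\to M_\sigma$ is a homotopy equivalence. Indeed, by proper base change the direct image of a locally constant sheaf on $M_\sigma$ is constant on open simplices, so its derived sections over $\st\sigma$ agree with its stalk at $x$ \cite[Section 8.1]{KS}. This applies to local systems and, by \cite[Section 7.3]{Lu}, to sheaves of groupoids. The inclusion is therefore an isomorphism on $\pi_1$ and on cohomology with all local coefficients.

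Put $C_\sigma=C(M_\sigma)$. These complexes form a diagram $C_\bullet$, with maps $C_\tau\to C_\sigma$ for $\sigma<\tau$. Its colimit over the simplices of a subcomplex $Y$ is $C(f^{-1}Y)$. Define $M'_\sigma$ and $C'_\bullet$ in the same way. The following is the small resolution theorem of \cite{GM2} in the form we need.

\begin{lemma}\label{L: theta}
The space of maps $\theta:C_\bullet\to C'_\bullet$ which are the identity on the simplices not in $S$ is contractible. Such a map is an equivalence.
\end{lemma}

\begin{proof}
Extend over the simplices $\sigma\subset S$ in order of decreasing dimension. At each step we must extend a map from $\colim_{\tau>\sigma}C_\tau=C(M_\sigma-f^{-1}\sigma^\circ)$ over $C_\sigma$. By general position the quotient has no homology below degree $r_c+2$, while $C'_\sigma$ has none above degree $r_c$. So Lemma \ref{L: unique} applies. Interchanging $f$ and $f'$ gives an inverse.
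\end{proof}

We call the colimit $\theta:C(M)\to C(M')$ the equivalence \emph{induced by $f$ and $f'$}. It is a map under $C(\bd X)$. The diagram for a finer triangulation is pulled back from the original one, so by uniqueness $\theta$ does not depend on the triangulation or on $S$.

\begin{remark}\label{R: restrict}
The map of diagrams gives equivalences $C(f^{-1}Y)\to C(f'^{-1}Y)$, natural in the subcomplex $Y$. If $f$ and $f'$ restrict to small resolutions of $Y$, then by uniqueness this is the equivalence induced by the restrictions.
\end{remark}

\begin{theorem}\label{T: invariance}
If $M$ and $M'$ are closed, then $\theta$ is a $Q$-equivalence.
\end{theorem}

\begin{proof}
Clearly $\theta$ is the identity on $H_0$. For a subcomplex $Y$, let $Q'(Y)=\colim_{\sigma\subset Y}Q(C'_\sigma)$. The skeleta of $Y$ filter this spectrum, and the layers are sums of the spectra $Q(C'_\sigma)[\dim\sigma]$. Since $C_*(M;\Z)=\colim C_*(M_\sigma;\Z)$, and similarly for $M'$, both $\theta_*\varphi_M$ and $\varphi_{M'}$ have preferred lifts to $\pi_nQ'(X)$. We show that the lifts are equal.

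Let $S_0$ be the $(n-5)$-skeleton of $S$. If $\sigma\subset S_0$ has codimension $c\geq5$, then
\[
\dim\sigma+2r_c\leq n-2\qquad\text{and}\qquad\dim\sigma+r_c+3\leq n-1.
\]
By Lemma \ref{L: Q}(3), $\pi_nQ'(S_0)=0$. So it is enough to compare the lifts in $Q'(X)/Q'(S_0)$, which depends only on the simplices not in $S_0$.

For such a simplex, $M_\sigma$ is either contractible or equivalent to a graph, and the inclusion $\st\sigma-S\to M_\sigma$ is an isomorphism on $\pi_1$. Thus $M_\sigma$ is the first Postnikov stage of $\st\sigma-S$, naturally in $\sigma$. The same is true of $M'_\sigma$. Away from $S_0$ we therefore have an equivalence of diagrams of \emph{spaces} $M_\sigma\simeq M'_\sigma$, compatible with the coverings. It commutes with $\Delta$, and by the proof of Lemma \ref{L: theta} it induces $\theta$. It takes the fundamental class in $H_n(M,f^{-1}S_0)$ to the one in $H_n(M',f'^{-1}S_0)$, because classes in these groups are determined by their restrictions to the open $n$-simplices. Hence the two lifts agree.
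\end{proof}

\section{Manifolds with boundary}\label{S: boundary}

Call a manifold $W$ \emph{admissible} if $W$ and $\bd W$ both have group $G$ and $(W,\bd W)$ is $2$-connected. The main result of this section is the following.

\begin{theorem}\label{T: relative}
Let $W$ and $W_i$, $i\in I$, be admissible manifolds of dimension $n\geq6$ with the same boundary, and let $h_i:C(W)\to C(W_i)$ be $Q$-equivalences. Suppose that $I$ is finite or that $\mathrm{Wh}(G)=0$. Then there are small resolutions $f:W\to X$ and $f_i:W_i\to X$, equal on the boundary, such that $f$ and $f_i$ induce $h_i$ up to homotopy under $C(\bd W)$.
\end{theorem}

The proof is by induction on $n$. Subsection \ref{S: decomp} constructs the decompositions, Subsection \ref{S: six} provides the start of the induction, and Subsection \ref{S: cone} completes the proof. Throughout we put
\[
q=\lfloor n/2\rfloor-1,\qquad a=n-q-2.
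\]
Thus $q\geq2$, and $a$ is $q$ or $q+1$.

\subsection{Realizing decompositions}\label{S: decomp}

We say that a decomposition has group $G$ if the hypersurface and both sides do.

\begin{lemma}\label{L: realize}
Let $V=P_0\cup_{E_0}V_0$ be a decomposition with group $G$ of a $d$-manifold, and let $C(P_0)\to D\to C(V)$ be a factorization of the inclusion. Suppose that $D/C(P_0)$ has degrees in $[2,k]$, that $C(V)/D$ has degrees $\geq q+1$, and that
\[
k\leq d-3,\qquad k\leq q+2,\qquad 2k-d+1\leq q.
\]
Then we can attach handles to $P_0$ in the interior of $V$, one for each basis element of $D/C(P_0)$, to obtain a decomposition $V=P\cup_EP^*$ with group $G$ and an equivalence $C(P)\simeq D$ under $C(P_0)$ and over $C(V)$.
\end{lemma}

\begin{proof}
Take the basis elements in order of increasing degree. By induction it is enough to realize one of lowest degree $i$. Up to equivalence, the corresponding enlargement of $C(P_0)$ over $C(V)$ is determined by a class in $H_i(\tilde V,\tilde P_0)=H_i(\tilde V_0,\tilde E_0)$.

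The pair $(\tilde V_0,\tilde E_0)$ has no homology in degrees $\leq m=\min(i-1,q)$, so it is $m$-connected. Since $i\leq m+2$, the class is represented by a disk, by (G1). Since $2i-d+1\leq m$, we can embed the disk with its boundary in the interior of $E_0$, by (G2) applied to $V_0-\bd V$. A regular neighborhood of the disk is the required handle. As $2\leq i\leq d-3$, the three fundamental groups are unchanged.
\end{proof}

\begin{proposition}\label{P: decomp}
In the situation of Theorem \ref{T: relative} there are decompositions $W=P\cup_EP^*$ and $W_i=P_i\cup_{E_i}P_i^*$ with group $G$, all inducing the same decomposition $A\cup_HA^*$ of the boundary, with the following properties.
\begin{enumerate}
\item The decomposition of the boundary has group $G$, and $E$ and the $E_i$ are admissible.
\item The complexes $C(P)$ and $C(P^*)$ have degrees $\leq q$.
\item Each $h_i$ is a union of equivalences $h_{P,i}$ and $h_{P^*,i}$ along a $Q$-equivalence $h_{E,i}:C(E)\to C(E_i)$.
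\item If $n=6$, then $P$ and each $P_i$ are obtained from $A\times[0,1]$ by attaching $3$-handles, and the attaching spheres of corresponding handles represent the same element of $\pi_2A$.
\end{enumerate}
\end{proposition}

\begin{proof}
Triangulate $W$, let $D$ be the chain complex of the $q$-skeleton, and let
\[
F=D\times_{C(W)}C(\bd W).
\]
Then $C(\bd W)/F\simeq C(W)/D$ has degrees $\geq q+1$. If $K_0$ is the $2$-skeleton of $\bd W$, there is a map $C(K_0)\to F$, and $F/C(K_0)$ has degrees $\geq2$. Keeping only the cells of degree $\leq a$ gives a factorization $C(K_0)\to Y\to F$ in which $Y/C(K_0)$ has degrees in $[2,a]$ and $F/Y$ has degrees $\geq a+1$.

The cofiber of $D/Y\to C(W,\bd W)$ is $(F/Y)[1]$, which has degrees $\geq a+2=n-q\geq4$. Since $W$ is admissible, $D/Y$ has no homology below degree $3$. It has degrees in $[2,a+1]$. If $n=6$ it is a stably free module in degree $3$. In that case we make it free by adding to $Y$ copies of $\Lambda[2]$ which map to zero in $F$; this does not affect the properties of $Y$.

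Apply Lemma \ref{L: realize} to $\bd W$, starting from a regular neighborhood of $K_0$, with $k=a$. We obtain $\bd W=A\cup_HA^*$ with $C(A)\simeq Y$, and hence factorizations
\[
C(A)\to D\to C(W),\qquad C(A)\to D\to C(W)\xrightarrow{h_i}C(W_i).
\]
Now apply the lemma to $W$ and to each $W_i$, starting from a collar on $A$, with $k=a+1$. This is allowed because $a+1\leq n-3$, $a+1\leq q+2$ and $2(a+1)-n+1\leq2$. We obtain $P$ and $P_i$ with $C(P)\simeq D\simeq C(P_i)$. Part 4 holds by construction, and Proposition \ref{P: split} gives part 3.

By excision $C(P^*,\bd P^*)\simeq(F/Y)[1]$ has degrees $\geq n-q$. Its dual $C(P^*)$ therefore has degrees $\leq q$, which gives part 2. Similarly $C(P,\bd P)$ has degrees $\geq n-q\geq4$. The complex $C(E,H)\simeq C(\bd P,A)$ is the fiber of $C(P,A)\to C(P,\bd P)$, so it has no homology below degree $3$. Hence $E$ is admissible, and so is $E_i$ by part 3.
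\end{proof}

\subsection{Dimension six}\label{S: six}

\begin{proposition}\label{P: six}
If $n=6$, each $h_{E,i}$ is homotopic under $C(H)$ to the map induced by a PL homeomorphism $E\to E_i$ which is the identity on $H$.
\end{proposition}

\begin{proof}
Write $W',P',E',h$ for $W_i,P_i,E_i,h_i$. In these dimensions we may take the manifolds and handles to be smooth. Let $V$ and $\rho$ be as in \eqref{E: rho}. The submanifold $P\cup_AP'$ of $V$ consists of $A\times[-1,1]$ with $3$-handles attached along a link of $2$-spheres at each end. By Proposition \ref{P: decomp}(4), corresponding components of the two links are joined by generically immersed cylinders $S^2\times[-1,1]\to A\times[-1,1]$. Together with the cores of the handles, these form immersed $3$-spheres $s_j$ in $V$. All double points lie on the cylinders.

The restriction of $\rho$ to $P\cup_AP'$ factors through $C(P')$, which has no homology in degree $3$. So $\rho_*[s_j]=0$, and $[s_j]$ lifts to the fiber $\Phi$ of $\rho$.

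A null-homotopy of $\rho_*\varphi_V$ lifts the composite
\[
C(W')^\vee[6]\xrightarrow{\rho^\vee}C(V)^\vee[6]\simeq C(V)
\]
to $\Phi$. We claim that the lift is an equivalence. Since $\rho$ is a retraction, $\Phi\to C(V,W')\simeq C(W,\bd W)$ is an equivalence. Its composite with the lift is $h^\vee$ followed by Lefschetz duality for $W$, and the claim follows.

So the Poincar\'e dual of $s_j$ has the form $y_j\rho$, with $y_j:C(W')\to\Lambda[3]$. Evaluating it on $[s_k]$ gives $\lambda(s_j,s_k)=0$. Lemma \ref{L: mu} gives
\[
\pm\tilde\mu(s_j)=(y_j)_*\rho_*\varphi_V=0.
\]
After adding a local double point to some of the cylinders, we have $\mu(s_j)=0$. The cylinders are simply connected and $A$ has group $G$, so the Whitney trick can be performed in the interior of $A\times[-1,1]$. It makes the cylinders disjoint and embedded.

The two links are therefore concordant, and by (G3) they are ambient isotopic in the interior of $A$. Their framings are unique because $\pi_2SO(3)=0$. This gives a homeomorphism $P\to P'$ fixing $A$, which restricts to a homeomorphism $E\to E'$ fixing $H$.

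Finally, $C(E,H)$ has no homology below degree $3$, and $C(E')\simeq C(E',H)^\vee[5]$ has none above degree $2$. By Lemma \ref{L: unique}, all maps $C(E)\to C(E')$ under $C(H)$ are homotopic.
\end{proof}

\subsection{Proof of Theorem \ref{T: relative}}\label{S: cone}

Take the decompositions of Proposition \ref{P: decomp}. There are small resolutions $e:E\to Z$ and $e_i:E_i\to Z$, equal on $H$, which induce the $h_{E,i}$. For $n\geq7$ this is the induction hypothesis, and for $n=6$ we take $Z=E$ and use Proposition \ref{P: six}.

We first arrange that each of $P,P^*,P_i,P_i^*$ is simple homotopy equivalent to a $q$-complex. For $q\geq3$ this is (G4) and the comment following it. For $q=2$ it is true after wedging with some number $s$ of $2$-spheres. If $I$ is finite, one $s$ works for all the pieces. If $\mathrm{Wh}(G)=0$, an $s$ which works for $P$ and $P^*$ works for all $P_i$ and $P_i^*$, by Proposition \ref{P: decomp}(3) and (G5).

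To add these spheres, attach an external collar $\bd W\times[0,1]$ to $W$ and to each $W_i$. Decompose the collar as the trace of moving $s$ trivial $2$-handles from $A^*$ to $A$ and $s$ others from $A$ to $A^*$. Up to homeomorphism, this attaches $s$ trivial $2$-handles to each side. It attaches one fixed cobordism to $E$ and to every $E_i$, and we attach the same cobordism to $Z$. Extend all the resolutions and chain maps by the identity. The collar does not change the manifolds or the $h_i$, so we return to the old notation.

Now map a $q$-complex into the interior of $P$ by a simple homotopy equivalence. Since $2q<n$, we may assume that the map is an embedding. The boundary $\bd P=A\cup_HE$ has group $G$, so the closed complement of a regular neighborhood of the image is an $s$-cobordism, hence a product. Thus $P$ is a regular neighborhood of a connected polyhedron $J$ of dimension $\leq q$.

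Regard $P$ as a derived neighborhood of a full subcomplex $J$. Its points have the form $(1-t)u+tv$ with $0\leq t\leq1/2$, where $u\in J$ and $v$ lies in a face disjoint from $J$. Sending this point to $[2t,(u+v)/2]$ defines a semialgebraic map from $P$ to the closed cone $c(\bd P)$. It collapses $J$ to the vertex and is a homeomorphism elsewhere. We treat the other pieces in the same way. Put
\[
X=c(A\cup_HZ)\cup_Zc(A^*\cup_HZ).
\]
Define $f$ on $P$ as the composite $P\to c(A\cup_HE)\to c(A\cup_HZ)$, and similarly on $P^*$. Define $f_i$ in the same way from $e_i$.

The fibers over the two vertices are connected and have dimension $\leq q$, and $n-2q-2\geq0$. Every other nontrivial fiber is a fiber of $e$ or $e_i$, and the set over which it occurs has gained one dimension. The closure of these sets misses $\bd X=A\cup A^*$. So $f$ and the $f_i$ are small resolutions.

By Remark \ref{R: restrict}, the equivalence $\theta$ induced by $f$ and $f_i$ is a union of maps $C(P)\to C(P_i)$ and $C(P^*)\to C(P_i^*)$, which restrict to the identity on the boundary and to $h_{E,i}$ on $C(E)$. The same is true of $h_i$. But $C(P,\bd P)$ has degrees $\geq n-q\geq q+2$ and $C(P_i)$ has degrees $\leq q$. By Lemma \ref{L: unique}, the map on $C(P)$ is determined by its restriction to $C(\bd P)$, and likewise for $P^*$. Hence $\theta\simeq h_i$ under $C(\bd W)$. \qed

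\section{Closed manifolds}\label{S: closed}

The following result and Theorem \ref{T: invariance} together prove Theorem \ref{T: main}.

\begin{theorem}\label{T: closed}
Let $M$ and $M_i$, $i\in I$, be closed manifolds of dimension $n\geq6$ with group $G$, and let $h_i:C(M)\to C(M_i)$ be $Q$-equivalences. Suppose that $I$ is finite or that $\mathrm{Wh}(G)=0$. Then there are an oriented pseudomanifold $X$ and small resolutions $f:M\to X$ and $f_i:M_i\to X$ such that $f$ and $f_i$ induce $h_i$.
\end{theorem}

To reduce this to Theorem \ref{T: relative} we remove neighborhoods of $2$-skeleta. We must identify these neighborhoods compatibly with the $h_i$, and for this we need a lemma.

Let $K$ be a finite simplicial $2$-complex with group $G$. Let $\mathcal A$ be the space of \emph{Poincar\'e pairs on $C(K)$}. A point of $\mathcal A$ is a map $B\to C(K)$, together with a point of degree $n$ in $Q(C(K))/Q(B)$ for which the associated map $(C(K)/B)^\vee[n]\to C(K)$ is an equivalence. An oriented $n$-dimensional regular neighborhood $N$ of $K$ gives a point of $\mathcal A$, with $B=C(\bd N)$. A homeomorphism $N\to N'$ \emph{over $K$} is an orientation-preserving PL homeomorphism with a homotopy making it compatible with the retractions to $K$. It gives a path in $\mathcal A$.

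\begin{lemma}\label{L: skeleton}
Let $n\geq6$, and let $N$ and $N'$ be oriented $n$-dimensional regular neighborhoods of $K$ with the same class $w_2\in H^2(K;\F_2)$. Every path from $N$ to $N'$ in $\mathcal A$ is homotopic to one given by a homeomorphism over $K$.
\end{lemma}

\begin{proof}
We first compute $\pi_1\mathcal A$. With $T=C(K)/B$, Lemma \ref{L: Q}(4) applied to $0\to T\leftarrow C(K)$ gives
\[
Q(C(K))/Q(B)\simeq Q(T)\times_{T\otimes T}(T\otimes C(K)).
\]
So a point of $\mathcal A$ consists of a complex $T$ with an equivalence $T^\vee[n]\to C(K)$, a point $\psi$ of degree $n$ in $Q(T)$, and a map $C(K)\to T$ with a homotopy from the composite to the map $T^\vee[n]\to T$ underlying $\psi$. The first and last of these are contractible choices. Hence $\mathcal A\simeq\Omega^{\infty+n}Q(T)$ with $T=C(K)^\vee[n]$.

The complex $T$ has degrees in $[n-2,n]$. By Lemma \ref{L: Q}(2), $\pi_1\mathcal A=\pi_{n+1}Q^v(T)$. The spectrum $Q^q(T)$ has no homotopy below degree $2n-4\geq n+2$. So by \eqref{E: visible}, $\pi_1\mathcal A$ is $\pi_{n+1}$ of the Tate term. That term is the tensor product of $T_\Z$ with a $\Z$-module spectrum having homotopy $\F_2$ in even degrees and $0$ in odd degrees. Therefore
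\begin{equation}\label{E: pi1}
\pi_1\mathcal A\cong\bigoplus_jH_{n+1-2j}(T_\Z;\F_2)=H^1(K;\F_2).
\end{equation}

Next we construct homeomorphisms. Both $N$ and $N'$ have one handle for each simplex of $K$. Identify the unions of the $0$-handles and $1$-handles. The attaching circles of corresponding $2$-handles are then homotopic, hence isotopic. The framings differ by a cochain in $C^2(K;\F_2)$ which represents $w_2(N)-w_2(N')=0$. Giving a full twist to the $1$-handles in the support of a cochain $\alpha\in C^1(K;\F_2)$ changes this difference by $\delta\alpha$. So there is a homeomorphism $N\to N'$ over $K$. In the same way, each cocycle $\alpha$ gives a homeomorphism $\gamma_\alpha:N\to N$ over $K$.

The mapping torus of $\gamma_\alpha$ is homotopy equivalent to $K\times S^1$. For a loop $z$ in $K$, its class $w_2$ takes the value $\alpha(z)$ on $z\times S^1$. On the other hand, the symmetric Poincar\'e pair of the mapping torus is obtained from the loop of $\gamma_\alpha$ in $\mathcal A$ by taking the colimit over $S^1$, and it determines the Wu class $v_2=w_2$. So distinct classes $[\alpha]$ give distinct elements of $\pi_1\mathcal A$. By \eqref{E: pi1} and counting, they give all its elements. Composing one homeomorphism $N\to N'$ with the $\gamma_\alpha$ now gives every homotopy class of paths.
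\end{proof}

\begin{proof}[Proof of Theorem \ref{T: closed}]
Let $K$ be the $2$-skeleton of a triangulation of $M$, and let $N$ be a regular neighborhood of $K$. By (G5) and general position, the composite $C(K)\to C(M)\to C(M_i)$ is induced by an embedding $K\to M_i$. Let $N_i$ be a regular neighborhood of its image. Let $W$ and $W_i$ be the closures of the complements of $N$ and $N_i$. They are admissible, since $K$ has codimension at least four and $C(W_i,\bd W_i)\simeq C(M,K)$.

By Proposition \ref{P: split}, $h_i$ is a union of the identification $C(N)\simeq C(K)\simeq C(N_i)$ and an equivalence $C(W)\to C(W_i)$, and it preserves the fundamental points of degree $n$ in the pushouts $Q(C(N),C(W))$ and $Q(C(N_i),C(W_i))$. Such a point is the same as a point of degree $n-1$ in $Q(C(\bd N))$ with null-homotopies in $Q(C(N))$ and $Q(C(W))$. So we have equivalences of the two Poincar\'e pairs which agree on the common boundary.

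The first of these is a path from $N$ to $N_i$ in $\mathcal A$. The map $h_i$ preserves the symmetric structure, hence the Wu class $v_2=w_2$. By Lemma \ref{L: skeleton}, we can deform the path into one given by a homeomorphism $g_i:N\to N_i$ over $K$, and we carry the second equivalence along. If we identify the boundaries by $g_i$, the second equivalence becomes a $Q$-equivalence $h'_i:C(W)\to C(W_i)$, and $h_i\simeq(g_i)_*\cup h'_i$.

Apply Theorem \ref{T: relative} to the $h'_i$, and glue $N$ to the resulting pseudomanifold along $\bd N$. Extend the resolutions by the identity of $N$ and by $g_i^{-1}$. By Remark \ref{R: restrict} they induce $(g_i)_*\cup h'_i\simeq h_i$.
\end{proof}

\section{Corollaries and an example}\label{S: cor}

\subsection{Corollaries}

Lemma \ref{L: Q}(1) gives the following special case of Theorem \ref{T: main}.

\begin{corollary}\label{C: odd}
Suppose that $G$ has no element of order two. Two closed manifolds of dimension $n\geq6$ with fundamental group $G$ are small resolutions of the same oriented pseudomanifold if and only if their symmetric Poincar\'e complexes over $\Z[G]$ are equivalent, for some identification of the fundamental groups. \qed
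\end{corollary}

An orientation-preserving homotopy equivalence induces a $Q$-equivalence, by naturality of $\Delta$. So for all groups we have the following.

\begin{corollary}\label{C: homotopy}
Let $M\to M'$ be an orientation-preserving homotopy equivalence of closed manifolds of dimension $n\geq6$. Then its chain map is induced by a pair of small resolutions $M\to X\leftarrow M'$. \qed
\end{corollary}

For example, homotopy equivalent lens spaces of dimension at least seven are small resolutions of a common space. Thus Reidemeister torsion and the $\rho$-invariant do not extend to pseudomanifolds compatibly with small resolutions.

\begin{corollary}\label{C: Novikov}
Let $G$ be finitely presented. The Novikov conjecture holds for $G$ if and only if any two closed manifolds with fundamental group $G$ which are small resolutions of the same oriented pseudomanifold have the same higher signatures.
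\end{corollary}

\begin{proof}
The conjecture is equivalent to rational injectivity of the $L$-theory assembly map \cite[Section 24]{Ra2}. If it holds, the higher signatures are determined by the symmetric Poincar\'e complex, and Theorem \ref{T: invariance} applies. The converse follows from Corollary \ref{C: homotopy}, after multiplying by copies of $\mathbb{CP}^2$ to reach dimension at least six.
\end{proof}

\subsection{Proof of Theorem \ref{T: example}}

Let $G=\Z\times\Z/2$, with generators $t$ of infinite order and $g$ of order two. Let $M_0$ be the boundary of a regular neighborhood in $\mathbb R^7$ of a finite $2$-complex with fundamental group $G$. Then $H_3(\tilde M_0)=0$. Put $M=M_0\#(S^3\times S^3)$. Its symmetric complex is the orthogonal sum of $C(M_0)$ and a hyperbolic plane in degree $3$, with basis $e,f$ represented by embedded spheres and $\lambda(e,f)=1$.

Put $e'=e+gf$. Since $\bar g=g$, we have $\lambda(e',e')=0$ and $\lambda(e',f)=1$. So the symmetric complex of $M$ has a self-equivalence $h$ which is the identity on $C(M_0)$, fixes $f$, and takes $e$ to $e'$. However,
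\[
\tilde\mu(e)=0,\qquad\tilde\mu(e')=g\neq0.
\]

The class $(t-1)e$ has zero self-intersection. So does $(t-1)e'$, because
\[
(t-1)g(t^{-1}-1)=(g+\bar g)-(tg+\overline{tg}).
\]
Both classes are therefore represented by embedded $3$-spheres, whose normal bundles are trivial. Let $M_1$ and $M_1'$ be the results of surgery on these two spheres. Both have fundamental group $G$.

The symmetric complex of the result of such a surgery is obtained by algebraic surgery \cite{Ra}. The data are the dual class $C(M)\to\Lambda[3]$ and a null-homotopy of the image of the symmetric structure in $Q^s(\Lambda[3])$. The null-homotopy is unique because $\pi_7Q^s(\Lambda[3])=0$. Hence $h$ induces an equivalence between the symmetric complexes of $M_1$ and $M_1'$.

Since $t-1$ is not a zero divisor, the annihilator of $(t-1)e$ under $\lambda$ is $\Lambda e$. So $H_3(\tilde M_1)=\Lambda e/(t-1)e$. By the Whitney trick, a sphere representing $e$ can be moved off the surgery sphere, so the generator is represented in $M_1$ by a sphere with $\tilde\mu=0$. By Lemma \ref{L: mu} its dual class takes $\varphi_{M_1}$ to zero. Every map $C(M_1)\to\Lambda[3]$ factors through this dual class, so every such map takes $\varphi_{M_1}$ to zero.

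In the same way, $e'$ gives an immersed sphere in $M_1'$ with $\tilde\mu=g$, and its dual class does not take $\varphi_{M_1'}$ to zero. So there is no $Q$-equivalence between $M_1$ and $M_1'$, for any identification of the fundamental groups and any choice of orientations. By Theorem \ref{T: invariance}, they are not small resolutions of a common pseudomanifold. \qed

\end{document}
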